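# Nonparametric Group Variable Selection Faster than Exhaustive Search under Arbitrary Dependence

Claude

*Autonomous unpublished manuscript*

## Abstract

In this article, we study the computation needed to find the $s$ groups of predictors, out of $M$, on which a multivariate nonparametric regression depends. Existing guarantees that allow both general interactions and general dependence among the predictors require about $M^s$ operations. We show that exhaustive search can be avoided for every distribution of the predictors. For fixed signal strength and $s\ge3$, the relevant groups are recovered exactly from $e^{O(s)}\log M$ observations in time $e^{O(s)}M^{0.791s}$. This matches the exponent previously known for noisy responses and independent uniform binary predictors. In particular, juntas can be learned faster than by enumeration under any distribution, and pairwise interactions can be found in subquadratic time. We also treat signals of arbitrary strength. When the conditional densities of the groups are bounded above and below, the exact minimax estimation rate is attained in time $M^{s-c}\mathrm{poly}(n)$ for some $c>0$. The results apply to group-sparse radial basis networks with latent factor errors.

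**Keywords:** Boosting, Fast matrix multiplication, Group variable selection, High dimension, Interaction search, Junta, Minimax rate, Nonparametric regression, Radial basis network.

## 1 Introduction

Connectome studies relate a few behavioral scores to a large number of network features. The features come in groups, one per brain region, and they are strongly correlated. The scientific question is which regions matter. Roy (2021) addressed it with a Gaussian radial basis function network (RBF-net) for a multivariate response and a group spike-and-slab prior. That article leaves open both selection consistency and scalable computation. The two are linked, since a consistency theorem is of limited use if the procedure has to inspect every candidate model.

The statistical side is well developed. Comminges and Dalalyan (2012) showed that $s$ relevant predictors among $M$ can be recovered, at fixed signal strength, from $e^{Cs}\log M$ observations, and that a condition of this form is necessary. Yang and Tokdar (2015) found the minimax estimation rate. Jiang and Tokdar (2021) proved selection consistency of a Gaussian process posterior for independent Gaussian predictors. These procedures maximize or sum over all subsets of size $s$. Faster methods assume low dimension (Lafferty and Wasserman, 2008), additivity (Ravikumar et al., 2009) or convexity (Xu et al., 2016).

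For binary data, the problem is known as learning juntas (Blum and Langley, 1997). Under the uniform distribution, Mossel et al. (2004) lowered the exponent by a constant factor. Valiant (2015) then obtained time $M^{0.6s}$ without noise and $M^{0.8s}$ with noise. Polynomial time is possible for randomly perturbed product measures (Kalai and Teng, 2008; Cornacchia et al., 2025) and for randomly perturbed Markov random fields with a known sparse graph (Chandrasekaran and Klivans, 2025). There is strong evidence against it in general (Blum et al., 1994; Vardi, 2026).

For an arbitrary distribution, we know of no earlier guarantee with an exponent below $s$, even for noiseless binary data. Valiant's method detects one large correlation against a background of small ones. Under dependence, a large share of all $M^s$ interactions may be strongly correlated with the response.

We obtain three results.

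1. For any joint distribution with a sub-Gaussian response, one can predict nearly as well as the best smooth model with interactions of order $k\ge3$ in time of order $M^{0.791k}$ (Theorem 1).
2. The relevant groups can be recovered exactly in the same time, provided each has non-negligible importance given the others (Theorem 2).
3. With no condition on signal strength, the minimax rate can be attained with an exponent strictly below $s$ (Theorem 3).

The main idea is to stop asking the search for the correct interaction. It may return any interaction whose correlation with the current residual is at least a fixed power of the best one. This weaker task needs no assumption on the background. Each returned term lowers the residual sum of squares, so the misleading terms are used up after a number of rounds that does not depend on $M$.

The search routine is an adaptation of earlier work. Aggregation into buckets, tensor powers and fast matrix multiplication are due to Valiant (2015) and Karppa et al. (2018). That coarse approximations of a maximum inner product can be found in subquadratic time was noted by Ahle et al. (2016) and Chen (2018). The fitting step is a weak greedy, or boosting, algorithm (Temlyakov, 2000; Bühlmann, 2006; Barron et al., 2008), and Feldman (2010) used boosting with a parity search under a fixed distribution. Our contribution is to show that this combination removes the assumptions on the design, and that a centered version of it loses nothing in the minimax rate.

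Section 2 describes the problem. Section 3 gives the methods and the main theorems, and Section 4 compares them with other results. Section 5 applies them to RBF-nets, and Section 6 discusses their limitations. All proofs are in the supplementary materials.

## 2 Problem description

### 2.1 Preliminaries

We observe $n$ independent copies of $(x,y)$. Here $x=(x_1,\dots,x_M)$ consists of $M\ge2$ groups $x_g\in[0,1]^m$, and $y\in\mathbb R^v$. The law of $x$ is unknown and may be discrete or singular. We write $f(x)=E(y\mid x)$, $x_A=(x_g)_{g\in A}$, and $x_{-g}$ for all groups other than $g$. For vectors in $\mathbb R^n$, let $\langle u,u'\rangle_n=n^{-1}\sum_iu_iu_i'$, with norm $\|\cdot\|_n$.

For $0<\alpha\le1$, put
$$\|h\|_\alpha=\sup|h|+\sup_{u\ne u'}\frac{|h(u)-h(u')|}{\|u-u'\|_\infty^\alpha}.$$
Let $\mathcal F(k,\alpha,L)$ consist of the functions $h=(h_1,\dots,h_v)$ such that, for each $q$,
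$$h_q(x)=\sum_{|A|\le k}h_{q,A}(x_A),\qquad \sum_A\|h_{q,A}\|_\alpha\le L. \tag{1}$$
Thus $k$ is the order of interaction. Taking $k=s$ covers every Hölder function of $s$ groups.

Running time counts arithmetic operations, comparisons and random draws. We use two facts about matrix multiplication.

- Two $N\times N$ matrices can be multiplied in time $N^{\omega+o(1)}$, where $2\le\omega<2.372$ (Vassilevska Williams et al., 2024).
- An $N\times N^{0.17}$ matrix and an $N^{0.17}\times N$ matrix can be multiplied in time $N^{2+o(1)}$ (Coppersmith, 1982).

Define
$$\gamma_k=\max\{\omega k/3,\ 1+k/3\}.$$
Then $\gamma_2=5/3$, and $\gamma_k=\omega k/3<0.791k$ for $k\ge3$.

### 2.2 Importance of a group

The importance of group $g$ is the increase in prediction error caused by omitting it:
$$\kappa_g^2=E\|f(x)-E\{f(x)\mid x_{-g}\}\|^2 .$$
Every function $h$ that does not involve $x_g$ satisfies
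$$E\|h(x)-f(x)\|^2\ge\kappa_g^2. \tag{2}$$
If $\kappa_g=0$, then $f$ has a version that omits $g$. Positive importance is therefore the natural identifiability condition.

## 3 Methodology

### 3.1 Interaction search

Let $\mathcal I$ be a finite set, and let $w\in\mathbb R^{\mathcal I}$ satisfy $\sum_i|w_i|\le1$. For $j\le k$ and $a\le N$, let $\psi_{j,a}\in[-1,1]^{\mathcal I}$ be arbitrary vectors. For a tuple $\mathbf a=(a_1,\dots,a_k)$, define
$$c(\mathbf a)=\sum_{i\in\mathcal I}w_i\prod_{j=1}^k\psi_{j,a_j}(i),\qquad c^*=\max_{\mathbf a}|c(\mathbf a)|.$$

**Lemma 1.** *Let $k,N\ge2$, $0<\rho\le1/2$ and $\Gamma\ge2$, and put $\theta=\log(1/\rho)/\log\Gamma$. There is a randomized algorithm that, whenever $c^*\ge\rho$, returns with probability at least $2^{-k-1}$ a tuple with $|c(\mathbf a)|\ge c^*/\Gamma$. Its running time can be bounded as follows.*

*(a) If $0<\eta\le1$ and $\theta\le\eta/4$, it is at most $C^k\rho^{-2}|\mathcal I|N^{\gamma_k+\eta k}$, where $C$ depends only on $\eta$.*

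*(b) If $\theta\le\theta_0$, it is at most $C\rho^{-2}|\mathcal I|N^{k-c}$, where $C$ and $c>0$ depend only on $k$ and $\theta_0$.*

The value $c(\mathbf a)$ of a returned tuple is easily computed. Keeping the best of $\lceil2^{k+1}\log(1/\delta)\rceil$ runs lowers the failure probability to $\delta$.

### 3.2 Prediction and group selection

Divide $[0,1]^m$ into $K$ equal cubes. The basic features are the constant $1$ and the indicators that $x_g$ lies in a given cube, so there are $N=MK+1$ of them. An *atom* is a product of $k$ basic features. Each response $y_q$ is fitted separately. Starting from $h=0$, we repeat the following steps.

1. Replace $h$ by $\lambda h$, where $\lambda\in[0,1]$ minimizes $\|y_q-\lambda h\|_n$.
2. Apply Lemma 1(a) with $w=(y_q-h)/n$. Let $\phi$ be the atom returned, and let $c=\langle y_q-h,\phi\rangle_n$.
3. If $|c|\ge\rho/\Gamma$, add $(\rho/\Gamma)\,\mathrm{sign}(c)\,\phi$ to $h$. Otherwise stop.

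The values of $K$, $\rho$ and $\Gamma$ are given in Section S.2.

**Theorem 1.** *Fix $m$, $0<\alpha\le1$ and $0<\eta\le1$. There is a constant $C=C(m,\alpha,\eta)$ with the following property. Let $k\ge2$, $L\ge1$, $\epsilon,\delta\in(0,1/2]$ and $H=Lv/\epsilon$. Let $(x,y)$ have any law with $E\exp(y_q^2)\le2$ for all $q$. If*
$$n\ge H^{Ck}\log(M/\delta),$$
*then the procedure runs in time*
$$nH^{Ck}M^{\gamma_k+\eta k}\log(1/\delta)$$
*and returns a function $\hat f$ of at most $H^{Ck}$ groups. With probability at least $1-\delta$,*
$$E\|y-\hat f(x)\|^2\le\inf_{h\in\mathcal F(k,\alpha,L)}E\|y-h(x)\|^2+\epsilon,$$
*where the expectation is over a new observation. For binary predictors with $m=1$, the factor $H^{Ck}$ may be replaced by $(2^kH)^C$.*

The moment condition only fixes the scale of a sub-Gaussian response. The model need not be correct, and the errors may be heteroscedastic and correlated across responses.

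A function from $\{0,1\}^s$ to $[-1,1]$ has an extension with $\|\cdot\|_1\le3$ in the notation of (1). Taking the sign of $\hat f$ therefore learns $s$-juntas to error $\epsilon$ under every distribution, in time $M^{\gamma_s+\eta s}\mathrm{poly}(2^s/\epsilon)$. This remains true when the labels are flipped at any fixed rate below $1/2$.

For selection, let $J$ be the set of groups used by $\hat f$. For each $g\in J$, refit without group $g$. Let $\hat S$ contain those $g$ whose removal raises the average squared residual by more than $4\epsilon$.

**Theorem 2.** *In the setting of Theorem 1, suppose that $f\in\mathcal F(k,\alpha,L)$ has a representation (1) involving only the groups in $S$. Suppose that $\kappa_g\ge\kappa$ for all $g\in S$, where $0<\kappa\le1$. Take $\epsilon=\kappa^2/8$. Then $\hat S=S$ with probability at least $1-\delta$, with the sample size and time bounds of Theorem 1.*

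Neither theorem requires $k$ to be fixed. For a general Hölder function of $s$ groups with fixed $L$, $v$ and $\kappa$, the requirement is $n\ge e^{Cs}\log M$. This is the form found by Comminges and Dalalyan (2012).

### 3.3 Estimation at the minimax rate

Theorem 1 loses a polynomial factor in $1/\epsilon$, so it does not give the minimax rate. We now remove this loss under the following assumptions, in which $s\ge2$, $m$, $v$, $\alpha>0$, $L$ and $\pi_0\in(0,1]$ are fixed.

- **(A1)** $y=f(x_S)+z$ with $|S|\le s\le M$. The error $z\sim N(0,\Sigma)$ is independent of $x$, and $\Sigma$ is unknown with diagonal entries at most 1.
- **(A2)** Each $f_q$ lies in the usual Hölder ball of order $\alpha$ and radius $L$.
- **(A3)** The conditional density of each $x_g$ given $x_{-g}$ lies in $[\pi_0,1/\pi_0]$.

Assumption (A3) permits dependence of any order and requires no smoothness. Put $d=sm$ and $r_n=n^{-\alpha/(2\alpha+d)}$. No estimator improves on the rate $r_n$, even when $S$ is known (Stone, 1982).

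We again treat one response at a time, and write $\mathbf y\in\mathbb R^n$ for its observed values. Let $\phi_1,\dots,\phi_K$ be a Lebesgue-orthonormal basis of the piecewise polynomials of degree less than $\alpha$ on cubes of side $1/\lceil n^{1/(2\alpha+d)}\rceil$ in $[0,1]^m$. For a set $A$ of groups, let $V_A$ be the tensor product space of functions of $x_A$. We also view $V_A$ as a subspace of $\mathbb R^n$, with orthogonal projection $P_A$. For $|A|=s$, define the $n\times n$ matrix
$$G_A(i,i')=\frac1n\prod_{g\in A}\sum_{u=1}^K\phi_u(x_{ig})\phi_u(x_{i'g}).$$

For a list $J$ of groups, let $W_J$ be the sum of the spaces $V_A$ over $A\subseteq J$ with $|A|\le s$. Let $R_J$ be the projection onto its orthogonal complement. The score of a set $A$ is
$$U_J(A)=\frac1n\left\{\mathbf y^TR_JG_AR_J\mathbf y-\hat\sigma_J^2\,\mathrm{tr}(R_JG_A)\right\},\qquad \hat\sigma_J^2=\frac{\mathbf y^TR_J\mathbf y}{\mathrm{tr}R_J}. \tag{3}$$

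Let $\Gamma=n^\nu$ for a small constant $\nu>0$. Start with $J=\emptyset$. In each of $T=\lceil\Gamma\log n\rceil$ rounds, use Lemma 1(b) to search for a set with large $|U_J(A)|$, and add its groups to $J$. Finally, let $\hat f$ be the best least squares fit among the spaces $V_A$ with $A\subseteq J$ and $|A|\le s$.

**Theorem 3.** *Assume (A1)–(A3). There are $c,\nu>0$, depending only on $(s,m,\alpha)$, and a constant $C$ such that the following holds whenever $\log M\le n^\nu$. The procedure runs in time $Cn^7M^{s-c}$, and with probability at least $1-C/n$,*
$$E\|\hat f(x)-f(x)\|^2\le Cn^{-2\alpha/(2\alpha+sm)}.$$
*Each component of $\hat f$ uses at most $s$ groups, and $\hat f$ uses every group with $\kappa_g^2>Cr_n^2$.*

The time bound is below $M^s$ once $M$ exceeds a fixed power of $n$. The centering in (3) is what preserves the rate. Signals are easier to detect than to estimate (Ingster and Suslina, 2003), and the centered score fluctuates at a level polynomially below $r_n^2$. This margin absorbs the factor $\Gamma$ lost in the search.

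## 4 Comparison

Table 1 lists worst-case exponents of $M$ for a general function of $s\ge3$ predictors or groups.

*Table 1. Exponents of the running time, rounded up.*

| Method | Predictors | Response | Exponent |
|---|---|---|---|
| Mossel et al. (2004) | uniform binary | binary, noiseless | $0.71s$ |
| Valiant (2015) | uniform binary | binary, noiseless | $0.6s$ |
| Valiant (2015) | uniform binary | binary, noisy | $0.8s$ |
| Comminges and Dalalyan (2012) | known density | real, noisy | $s$ |
| Theorems 1 and 2 | arbitrary | multivariate, noisy | $0.8s$ |

The two entries $0.8s$ are both $\omega s/3$. Noisy sparse parity under the uniform distribution is a special case of Theorem 2, so a smaller exponent there would also improve Valiant's bound for that problem. For $k=2$, our exponent is $5/3$. The subquadratic interaction search of Thanei et al. (2018) needs the strongest interaction to be separated from the bulk of the others, whereas Theorem 2 does not.

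It matters that $\hat f$ may use more than $s$ groups. Solving the best-subset problem itself appears to need exhaustive search. The $s$-orthogonal vectors hypothesis, which follows from the randomized strong exponential time hypothesis (Williams, 2005), states the following. For each $\eta>0$ there is a $C$ such that no randomized algorithm decides, in time $O(M^{s-\eta})$, whether $M$ given vectors in $\{0,1\}^{\lceil C\log M\rceil}$ include $s$ with zero coordinatewise product. The next statement is a form of a standard reduction (see Pătraşcu and Williams, 2010), included for contrast.

**Proposition 1.** *Assume this hypothesis, and fix $s\ge2$ and $\eta>0$. There is a $C'$ such that no algorithm running in time $O(M^{s-\eta})$ does the following. Given samples from any binary law in which $y$ is a function of $s$ predictors, it returns with probability $2/3$ a set $A$ of size $s$ with $E\{y-E(y\mid x_A)\}^2<1/(C'\log M)$.*

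Theorem 1 reaches the same accuracy, for $s\ge3$, in time $O(M^{0.8s})$ by using polylogarithmically many predictors. Under the importance condition, Theorem 2 then removes the extra ones.

## 5 Application to radial basis networks

The model of Roy (2021) has mean functions
$$f_q(x)=\sum_{j}\lambda_{q,j}\exp\{-(x-\mu_{q,j})^T\mathbf D\boldsymbol\Omega\mathbf D(x-\mu_{q,j})\},$$
where $\mathbf D$ is diagonal, and Gaussian errors with a latent factor covariance. If $\mathbf D$ vanishes outside $s$ groups, then $f$ is a smooth function of those groups. After rescaling the response, Theorems 1–3 apply under their stated conditions. Theorem 2 thus gives consistent group selection in this model without any restriction on the correlation among the features beyond identifiability.

The model contains the hard cases. Take binary predictors, let $\mathbf D\boldsymbol\Omega\mathbf D$ be the identity on $S$, and use centers $(t_j,\dots,t_j)$ with distinct $t_0,\dots,t_s\in[0,1]$. The $j$th unit equals $\exp\{-st_j^2+(2t_j-1)\sum_{g\in S}x_g\}$. By invertibility of the Vandermonde matrix, these $s+1$ units span all functions of $\sum_{g\in S}x_g$, including parity. Under the uniform design, any fewer than $s$ predictors are then independent of the response, so marginal screening fails.

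Theorem 2 also has a Bayesian consequence. Suppose that the parameters are drawn from a prior $\Pi$ under which its assumptions hold with probability at least $1-\delta$, and that the data are drawn from the model. Then
$$E\,\Pi(S\ne\hat S\mid\text{data})=P(S\ne\hat S)\le2\delta .$$
The left side is the expected total variation distance between the posterior and its restriction to the single model $\hat S$. On average over the prior, the sum over all models can therefore be replaced by the search of Section 3.2.

## 6 Discussion

We showed that dependence among the predictors does not force exhaustive search in nonparametric group selection. At fixed signal strength, the exponent known for noisy data under the uniform distribution holds for every distribution. For weak signals, the exact minimax rate is compatible with an exponent below $s$.

The results concern what is computationally possible. The constants are large, fast matrix multiplication is rarely practical, and the saving $c$ in Theorem 3 is small. The running time is not polynomial with an exponent free of $s$, and the parity example suggests that it cannot be. We have not analyzed the mixing of the Markov chain of Roy (2021).

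Two questions remain. One is whether the noiseless exponent $0.6s$ extends to arbitrary distributions. The other is whether Theorem 3 extends to the range where the term $s\log M/n$ dominates the minimax risk. The margin between detection and estimation used in our proof disappears there.

## Supplementary materials

### S.1 Proof of Lemma 1

**The algorithm.** We may assume $w\neq0$. Choose block sizes $b_1,\dots,b_k$, and put $B=\prod_jb_j$. For each $j$, partition $\{1,\dots,N\}$ into $\lceil N/b_j\rceil$ blocks of size at most $b_j$. A *bucket* $\mathbf u=u_1\times\dots\times u_k$ is a product of one block for each $j$. Put $t=\lceil\log(2B)/\log\Gamma\rceil$, so that
$$(2B)^{1/t}\le\Gamma,\qquad \rho^{-t}\le\rho^{-1}(2B)^\theta. \tag{4}$$

Draw independent uniform signs $\sigma_{j,a}$ once. A *pseudo-observation* consists of $t$ independent indices $I_1,\dots,I_t$, with $P(I_l=i)=|w_i|/\|w\|_1$. For it, define
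$$\xi=\prod_{l=1}^t\|w\|_1\mathrm{sign}(w_{I_l}),\qquad Z_{j,u}=\sum_{a\in u}\sigma_{j,a}\prod_{l=1}^t\psi_{j,a}(I_l),\qquad X_{\mathbf u}=\xi\prod_{j=1}^kZ_{j,u_j}.$$
For an even integer $q\ge2$, draw
$$Q=\left\lceil64(2q)^{k+1}\rho^{-2}(2B)^{1+2\theta}N^{2k/q}\right\rceil$$
independent pseudo-observations. Let $Y_{\mathbf u}$ be the average of $X_{\mathbf u}$ over them. Find the bucket with the largest $|Y_{\mathbf u}|$, evaluate $c(\mathbf a)$ for every tuple in it, and return the best one.

**Correctness.** Given the signs, $Y_{\mathbf u}$ has mean
$$\bar Y_{\mathbf u}=\sum_{\mathbf a\in\mathbf u}c(\mathbf a)^t\prod_j\sigma_{j,a_j}. \tag{5}$$

We first bound the sampling error. Given a pseudo-observation, the variables $Z_{j,u_j}$ are independent over $j$. By Khintchine's inequality, each has $L^q$ norm at most $\sqrt{qb_j}$. Since $|\xi|\le1$, we get $\|X_{\mathbf u}\|_{L^q}\le q^{k/2}\sqrt B$. Symmetrization given the signs, followed by the inequalities of Khintchine and Minkowski, gives
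$$\|Y_{\mathbf u}-\bar Y_{\mathbf u}\|_{L^q}\le2\sqrt{q/Q}\,\|X_{\mathbf u}\|_{L^q}\le2q^{(k+1)/2}\sqrt{B/Q}.$$
There are at most $N^k$ buckets. Markov's inequality, (4) and the choice of $Q$ yield
$$P\left(\max_{\mathbf u}|Y_{\mathbf u}-\bar Y_{\mathbf u}|>\rho^t/4\right)\le N^k\left(8q^{(k+1)/2}\rho^{-t}\sqrt{B/Q}\right)^q\le2^{-k-1}.$$

Next, let $\mathbf a^*$ attain $c^*$, and let $\mathbf u^*$ be its bucket. Fix all signs except the $k$ signs $\sigma_{j,a_j^*}$. By (5), the average of $\bar Y_{\mathbf u^*}\prod_j\sigma_{j,a_j^*}$ over their $2^k$ values is $c(\mathbf a^*)^t$. Hence $|\bar Y_{\mathbf u^*}|\ge(c^*)^t$ with probability at least $2^{-k}$.

If $c^*\ge\rho$, it follows that with probability at least $2^{-k-1}$ the chosen bucket has $|\bar Y_{\mathbf u}|\ge(c^*)^t/2$. The sum (5) has at most $B$ terms, so one of them has $|c(\mathbf a)|^t\ge(c^*)^t/(2B)$. By (4), this tuple satisfies $|c(\mathbf a)|\ge c^*/\Gamma$.

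**Running time.** Split the $k$ positions into the first $k_1=\lfloor k/2\rfloor$ and the last $k_2=k-k_1$. Let $N_1$ and $N_2$ be the numbers of combinations of blocks in the two parts. The array $(QY_{\mathbf u})$ is the product of an $N_1\times Q$ matrix and a $Q\times N_2$ matrix. Apart from this multiplication, the cost is
$$O\{Qt(kN+|\mathcal I|)+kQ(N_1+N_2)+N_1N_2+kB|\mathcal I|\},\qquad t=O(k\log N). \tag{6}$$

For (a), take $b_j=\lceil N^{1-k/(3k_i)}\rceil$ for the positions in part $i$. The exponents are nonnegative because $k\le3k_1$. Then $B$, $N_1$ and $N_2$ are all at most $2^kN^{k/3}$. With $q\ge8/\eta$, we have $Q\le C^k\rho^{-2}N^{k/3+\eta k/2}$. The multiplication splits into $C^k\rho^{-2}N^{\eta k/2}$ square products of side $\lceil2^kN^{k/3}\rceil$. Each costs at most $C^kN^{(\omega+\eta)k/3}$. Together with (6), this proves (a).

For (b), take $b_j=\lceil N^\beta\rceil$ for all $j$. Choose $\beta\le1/10$ small and $q$ large, so that $Q\le C\rho^{-2}N^{1/10}\le C'\rho^{-2}N_1^{1/9}$. Coppersmith's bound, applied block by block, performs the multiplication in time
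$$\rho^{-2}N_1N_2N^{o(1)}=\rho^{-2}N^{k(1-\beta)+o(1)}.$$
Together with (6), this proves (b) with $c=\beta$. ∎

### S.2 Proof of Theorem 1

Put $\epsilon'=\epsilon/v$. Use cubes of side $1/\ell$, where $\ell=\lceil(12H)^{1/\alpha}\rceil$, so that $K=\ell^m$. Set
$$R=LK^k,\qquad\rho=\frac{\epsilon'}{8R},\qquad\Gamma=\rho^{-4/\eta},\qquad\tau=\frac\rho\Gamma,\qquad\zeta=\frac{\epsilon'\tau^2}{12}.$$
The quantities $K^k$, $1/\rho$, $1/\tau$ and $1/\zeta$ are all at most $H^{Ck}$. Let $\mathcal B$ be the set of linear combinations of atoms whose coefficients have $\ell_1$ norm at most $1/\tau$.

**Sampling error.** Let $\mathcal E$ be the event that, for all atoms $\phi,\phi'$ and all $q$,
$$|\langle\phi,\phi'\rangle_n-E\phi\phi'|\le\zeta,\qquad|\langle y_q,\phi\rangle_n-Ey_q\phi|\le\zeta,\qquad\|y_q\|_n\le1 .$$
Atoms are bounded by 1, $y_q$ is sub-Gaussian, and $Ey_q^2\le\log2$. The inequalities of Hoeffding and Bernstein give $P(\mathcal E^c)\le CvN^{2k}e^{-cn\zeta^2}$. This is at most $\delta/2$ under the condition on $n$.

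Define $\mathcal L_q(h)=E(h^2-2y_qh)$, and let $\hat{\mathcal L}_q$ be its empirical version. On $\mathcal E$,
$$\sup_{h\in\mathcal B}|\hat{\mathcal L}_q(h)-\mathcal L_q(h)|\le3\zeta/\tau^2=\epsilon'/4. \tag{7}$$

**Termination.** Step 1 increases neither $\|y_q-h\|_n$ nor the coefficient norm. Each update in Step 3 lowers $\|y_q-h\|_n^2$ by at least $2\tau^2-\tau^2=\tau^2$. On $\mathcal E$, there are therefore at most $\tau^{-2}$ updates, and we cap the procedure at this number. The output $\hat f_q$ lies in $\mathcal B$ and uses at most $k\tau^{-2}$ groups. Throughout, $\sum_i|w_i|\le\|y_q-h\|_n\le1$, so Lemma 1(a) applies with $\theta=\eta/4$.

Repeat each search often enough that all of them succeed with probability at least $1-\delta/2$. The stated running time follows from Lemma 1(a) and $N\le2KM$. At termination,
$$\max_\phi|\langle y_q-\hat f_q,\phi\rangle_n|<\rho,\qquad\langle y_q-\hat f_q,\hat f_q\rangle_n\ge0. \tag{8}$$
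The first inequality holds because the search would otherwise have returned a value of at least $\tau$. The second is the optimality condition of Step 1.

**Comparison with the class.** Let $h_q$ satisfy (1). Since zero belongs to the class, we may assume $E(y_q-h_q)^2\le1$. Replace each $h_{q,A}$ by its values at the centers of the product cells. The resulting function $\tilde h$ is a combination of atoms with coefficient norm at most $R\le1/\tau$. It also satisfies $\sup|\tilde h-h_q|\le L\ell^{-\alpha}\le\epsilon'/12$. Hence $\mathcal L_q(\tilde h)\le\mathcal L_q(h_q)+\epsilon'/4$.

By convexity and (8),
$$\hat{\mathcal L}_q(\hat f_q)-\hat{\mathcal L}_q(\tilde h)\le2\langle y_q-\hat f_q,\tilde h-\hat f_q\rangle_n\le2\rho R=\epsilon'/4 .$$
Applying (7) to $\hat f_q$ and to $\tilde h$ gives $\mathcal L_q(\hat f_q)\le\mathcal L_q(h_q)+\epsilon'$. Summing over $q$ proves the bound. For binary predictors, take $K=2$ with the two points as cells, so that there is no discretization error. ∎

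### S.3 Proof of Theorem 2

On $\mathcal E$, the preceding argument applies to a run on any subset of the groups, provided its searches succeed. There are at most $H^{Ck}+1$ runs, so we can make all searches succeed with probability at least $1-\delta/2$ within the same time bound.

Write $\mathcal R(h)=E\|h-f\|^2=\sum_q\{\mathcal L_q(h_q)-\mathcal L_q(f_q)\}$. Then $\mathcal R(\hat f)\le\epsilon<\kappa^2$, and (2) gives $J\supseteq S$.

Let $\hat f^{-g}$ be the fit without group $g$. If $g\notin S$, then $f$ belongs to the class on the remaining groups, so $\mathcal R(\hat f^{-g})\le\epsilon$. If $g\in S$, then $\mathcal R(\hat f^{-g})\ge8\epsilon$ by (2). By (7), the observed increase in average squared residual is within $\epsilon/2$ of $\mathcal R(\hat f^{-g})-\mathcal R(\hat f)$. It is thus at most $1.5\epsilon$ in the first case and at least $6.5\epsilon$ in the second. ∎

### S.4 Proof of Theorem 3

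It suffices to treat one response, with error variance $\sigma^2\le1$, and large $n$. Enlarge $S$ so that $|S|=s$. Below, $c$ and $C$ denote positive constants that may change from line to line, and $\|\cdot\|_2$ is the Lebesgue $L^2$ norm. We use three standard inequalities (Tropp, 2012; Boucheron et al., 2013).

- **(I1)** Consider $n$ i.i.d. positive semidefinite $D\times D$ matrices of norm at most $B$, whose mean has eigenvalues in $[a,a']$. Their average has eigenvalues in $[a/2,2a']$, except with probability $2De^{-na/(8B)}$.
- **(I2)** If $\mathbf z\sim N(0,\sigma^2I)$ and $A$ is positive semidefinite, then $|\mathbf z^TA\mathbf z-\sigma^2\mathrm{tr}A|\le2\|A\|_F\sqrt t+2\|A\|_{op}t$, except with probability $2e^{-t}$.
- **(I3)** Let $\boldsymbol\xi$ have independent coordinates bounded by $B$, and let $\Phi\ge0$ be convex and 1-Lipschitz. For $t\ge1$, we have $\Phi(\boldsymbol\xi)\ge\{E\Phi(\boldsymbol\xi)^2\}^{1/2}-CB\sqrt t$, except with probability $4e^{-t}$.

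Put $D=K^s\asymp nr_n^2$, $\alpha_1=\min(\alpha,1)$ and $t_n=n^{3\nu}$. Choose $\nu$ so small that
$$n^{5\nu}/D\to0,\qquad n^{2s\nu}r_n^{4\alpha_1/(2\alpha_1+d)}\to0. \tag{9}$$
The second condition implies $n^{2s\nu}r_n^2\to0$, and hence $t_nr_n^2\to0$.

All lists considered have $|J|\le sT$. Therefore $\dim W_J\le n^{2s\nu}D\le n/2$. The number of pairs $(J,A)$ with $|A|=s$ is at most $e^{t_n}$. Write $\mathbf f$ and $\mathbf z$ for the vectors of means and errors, and put $\mathbf e_J=R_J\mathbf f$. Each of Steps 1–4 below holds uniformly in $J$ and $A$, except with probability $C/n$.

**Step 1: equivalence of norms.** By (A3), the density of $x_A$ lies in $[\pi_0^{|A|},\pi_0^{-|A|}]$. Let $|A|=|A'|=s$. The Lebesgue projections onto $V_A$ and $V_{A'}$ commute. Hence $V_A+V_{A'}$ is the orthogonal sum of $V_A$ and a subspace of $V_{A'}$. It therefore has an orthonormal basis whose sum of squares is bounded pointwise by $CD$. By (I1) and a union bound over $M^{2s}$ pairs,
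$$c\|h\|_2\le\|h\|_n\le C\|h\|_2\qquad\text{for all }h\in V_A+V_{A'}. \tag{10}$$
In particular, $G_A$ has range $V_A$ and rank $D$, and its nonzero eigenvalues lie in $[c,C]$. Thus
$$u_J(A):=\langle\mathbf e_J,G_A\mathbf e_J\rangle_n\asymp\|P_A\mathbf e_J\|_n^2. \tag{11}$$

**Step 2: approximation.** For $S'\subseteq S$, let $f_{S'}$ be the Lebesgue average of $f$ over the groups in $S\setminus S'$. Put $\Delta(S')=\|f-f_{S'}\|_2$. Each $f_{S'}$ lies in the Hölder ball, so some $h_{S'}\in V_{S'}$ is within $Cr_n$ of it in supremum norm. Bernstein's inequality for the $2^s$ bounded functions $(f-f_{S'})^2$ gives
$$\|f-h_{S'}\|_n\le C_1\{\Delta(S')+r_n\}. \tag{12}$$

**Step 3: a list cannot imitate a missing group.** For $j\in S$, put $F_j=f-f_{S\setminus\{j\}}$. We claim that
$$\|\mathbf e_J\|_n\ge c\|F_j\|_2\qquad\text{whenever }j\notin J\text{ and }\|F_j\|_2\ge r_n. \tag{13}$$

Condition on all groups other than $j$, in all observations. Then $R_J$ is fixed. Also $\mathbf f=\boldsymbol\mu+\boldsymbol\xi$, where $\boldsymbol\mu$ is fixed and the $\xi_i$ are independent, centered and bounded by $2L$. Their variances $v_i$ satisfy
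$$\pi_0\int F_j(x_i)^2\,dx_{ij}\le v_i\le\|F_j\|_\infty^2 .$$
Unconditionally, the $v_i$ are i.i.d. and bounded, with mean at least $\pi_0^s\|F_j\|_2^2$. By Chernoff's inequality, $\sum_iv_i\ge cn\|F_j\|_2^2$, except with probability $e^{-cD}$.

The function $F_j$ is bounded and $\alpha_1$-Hölder on $[0,1]^d$. Integrating near a point where $|F_j|$ is largest gives $\|F_j\|_2^2\ge c\|F_j\|_\infty^{2+d/\alpha_1}$. Since $\|F_j\|_2\ge r_n$, it follows from (9) that
$$\frac{\|F_j\|_\infty^2\dim W_J}{n\|F_j\|_2^2}\le Cn^{2s\nu}r_n^{2-2d/(2\alpha_1+d)}\to0 .$$
The conditional expectation of $n\|\mathbf e_J\|_n^2$ is therefore at least
$$\sum_i(R_J)_{ii}v_i\ge\sum_iv_i-\|F_j\|_\infty^2\dim W_J\ge cn\|F_j\|_2^2 .$$
Apply (I3) to the Euclidean norm of $R_J(\boldsymbol\mu+\boldsymbol\xi)$, with $t=2t_n$, and take a union bound over $J$. Since $t_n=o(D)$ and $D\le Cn\|F_j\|_2^2$, this proves (13).

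**Step 4: noise in the scores.** Condition on the design. Expanding (3) gives
$$U_J(A)-u_J(A)=2\langle R_JG_A\mathbf e_J,\mathbf z\rangle_n+\frac{\mathbf z^TR_JG_AR_J\mathbf z-\sigma^2\mathrm{tr}(R_JG_A)}n+(\sigma^2-\hat\sigma_J^2)\frac{\mathrm{tr}(R_JG_A)}n .$$
By Step 1, $R_JG_AR_J$ has operator norm at most $C$. Its trace and squared Frobenius norm are at most $CD$. Use Gaussian tail bounds and (I2), with $t=2t_n$, together with a union bound. They give $|\hat\sigma_J^2-\sigma^2|\le C(\|\mathbf e_J\|_n^2+\sqrt{t_n/n})$, and
$$|U_J(A)-u_J(A)|\le C\left\{\|\mathbf e_J\|_n\sqrt{t_n/n}+\sqrt{Dt_n}/n+\|\mathbf e_J\|_n^2D/n\right\}. \tag{14}$$
They also show that $\|\mathbf y\|_n\le C$, and that the projection of $\mathbf z$ onto each space $V_A+V_{A'}$ has $\|\cdot\|_n$ norm at most $Cr_n$.

**Step 5: the search.** The score has the form required by Lemma 1. Take $\mathcal I=\{1,\dots,n\}^2$, $N=M$ and $k=s$. Let $w$ be the matrix $R_J\mathbf y\mathbf y^TR_J-\hat\sigma_J^2R_J$, divided by the sum of its absolute entries. That sum is at most $Cn^2$.

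To exclude repeated groups, we use color coding (Alon et al., 1995). Give each group an independent uniform color in $\{1,\dots,s\}$. If $g$ has color $j$, let
$$\psi_{j,g}(i,i')=\frac1{CK}\sum_u\phi_u(x_{ig})\phi_u(x_{i'g}),$$
with $C$ large enough that this lies in $[-1,1]$. Otherwise let $\psi_{j,g}=0$.

A tuple has $c(\mathbf a)=0$ unless its $j$th entry has color $j$ for every $j$. In that case its entries form a set $A$ of size $s$, and $U_J(A)$ equals $c(\mathbf a)$ times a common positive factor of at most $CD$. The groups of $S$ receive distinct colors with probability at least $s^{-s}$. When they do, and $U_J(S)\ge cr_n^2$, we have $c^*\ge n^{-2}$.

Apply Lemma 1(b) with $\rho=n^{-2}$ and $\theta_0=2/\nu$. Repeat it $C\log n$ times with fresh colors, and keep the best set. Except with total probability $C/n$, every round in which $U_J(S)\ge cr_n^2$ then returns a set $A$ with
$$|U_J(A)|\ge U_J(S)/\Gamma. \tag{15}$$
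Each call costs $Cn^6M^{s-c}$, and there are $O(n)$ calls. The projections and the final least squares fits cost $O(n^4)$ in total. This gives the stated running time.

**Step 6: progress.** Consider a round with $S'=J\cap S$ and $\Delta:=\Delta(S')>C_0r_n$, where $C_0$ is a large constant. The Efron–Stein inequality gives $\Delta^2\le\sum_{j\in S\setminus S'}\|F_j\|_2^2$. So some $j\in S\setminus J$ has $\|F_j\|_2\ge\Delta/\sqrt s\ge r_n$. By (12) and (13),
$$c\Delta\le\|\mathbf e_J\|_n\le2C_1\Delta, \tag{16}$$
where $c$ does not depend on $C_0$.

Now $h_{S'}\in W_J$, $h_S-h_{S'}\in V_S$ and $\Delta(S)=0$. Hence, by (12),
$$\|\mathbf e_J\|_n^2=\langle\mathbf e_J,f-h_S\rangle_n+\langle\mathbf e_J,h_S-h_{S'}\rangle_n\le C_1r_n\|\mathbf e_J\|_n+3C_1\Delta\|P_S\mathbf e_J\|_n .$$
For large $C_0$, the first term on the right is at most half of the left side. Then (16) gives $\|P_S\mathbf e_J\|_n\ge c\Delta$, and (11) gives $u_J(S)\ge c\Delta^2$.

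By (16) and $D/n\le C\Delta^2$, the bound (14) is at most $C\Delta^2(\sqrt{t_n/D}+r_n^2)$. By (9), this is $o(\Delta^2/\Gamma)$. Therefore $U_J(S)\ge c\Delta^2$. By (15), the returned set $A$ has $u_J(A)\ge c\Delta^2/\Gamma$. Since $W_{J\cup A}\supseteq W_J+V_A$, another use of (11) gives
$$\|\mathbf e_{J\cup A}\|_n^2\le\|\mathbf e_J\|_n^2-\|P_A\mathbf e_J\|_n^2\le\|\mathbf e_J\|_n^2-c\Delta^2/\Gamma .$$
By the upper bound in (16), this can happen in at most $C\Gamma$ consecutive rounds with the same $S'$. The set $S'$ can grow at most $s$ times, and $\Delta(S')$ does not increase as it grows. After $T=\lceil\Gamma\log n\rceil$ rounds, we therefore have $\Delta(J\cap S)\le C_0r_n$.

**Step 7: the final fit.** The function $h=h_{J\cap S}$ is one of the candidates, and $\|f-h\|_n\le Cr_n$ by (12). Let $\hat A$ be the selected set. The least squares inequality and Step 4, applied to $\hat f-h\in V_{\hat A}+V_S$, give
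$$\|\hat f-f\|_n^2\le\|h-f\|_n^2+2\langle\mathbf z,\hat f-h\rangle_n\le Cr_n^2+Cr_n\|\hat f-h\|_n .$$
Thus $\|\hat f-f\|_n\le Cr_n$, and so $\|\hat f-h_S\|_n\le Cr_n$. By (10), $\|\hat f-h_S\|_2\le Cr_n$. Since $\sup|f-h_S|\le Cr_n$ and the density of $x_{\hat A\cup S}$ is bounded, $E(\hat f-f)^2\le Cr_n^2$. The statement about important groups follows from (2). ∎

### S.5 Proof of Proposition 1

Let $b_1,\dots,b_M\in\{0,1\}^D$ be an instance, with $D=\lceil C\log M\rceil$. Let $(x,y)$ be uniform on $D+1$ points. For $1\le i\le D$, point $i$ has $x_g=b_g(i)$ for all $g$, and $y=0$. Point $0$ has all $x_g=1$, and $y=1$. Samples from this law are easy to simulate.

If the vectors indexed by $A$ have zero product, then $y=\prod_{g\in A}x_g$. Otherwise, some point $i$ agrees with point $0$ on $A$, and
$$E\{y-E(y\mid x_A)\}^2\ge\frac1{2(D+1)}.$$
Choose $C'$ with $C'\log M\ge2(D+1)$. Running the supposed algorithm with a time limit, and checking the set it returns, decides the instance in time $O(M^{s-\eta})$, taking $\eta<1$ without loss of generality. This contradicts the hypothesis. ∎
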